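\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\sR}{\mathsf R}\newcommand{\sS}{\mathsf S}\newcommand{\sZ}{\mathsf Z}
\newcommand{\fG}{\mathfrak G}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Intervals of eigenvalues]{Intervals of eigenvalues\\ for the singular $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

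\begin{document}

\begin{abstract}
We show that the Dirichlet spectrum of the $p$-Laplacian can have interior points, for every $p\in(1,2)$ and in every dimension $N\ge3$.

More precisely, we construct a bounded connected open set on which every number in a certain interval is an eigenvalue, with a continuum of pairwise non-proportional eigenfunctions. The equation contains no weight and no potential.

If connectedness is not required, the spectrum can contain the half-line $[(1+\tau)\lambda_1,+\infty)$, with $\tau>0$ as small as one wishes. The value $\tau=0$ is impossible, since $\lambda_1$ is isolated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear eigenvalues and the structure of the spectrum}

Given a bounded open set $\Omega\subset\R^N$, we denote by $\spec(\Omega)$ the set of numbers $\lambda$ for which
\begin{equation}\label{EIG}
-\Delta_pu=\lambda|u|^{p-2}u\quad\text{in }\Omega,\qquad u\in W^{1,p}_0(\Omega),
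\end{equation}
has a nontrivial weak solution. For $p=2$ this set is a divergent sequence. For $p\ne2$ it is closed, its minimum $\lambda_1(\Omega)$ is isolated \cite{Lin}, and it contains the divergent sequences given by minimax methods, such as the one based on the cohomological index \cite{Per}.

That sequence underlies the existence theory of Dipierro, Perera, Sportelli and Valdinoci \cite{DPSV} for critical problems driven by the operators $\int(-\Delta)^s_p\,d\mu(s)$, where solutions are found for $\lambda$ slightly below a minimax eigenvalue. Other results, beginning with the nonlinear Fredholm alternative \cite{FNSS}, require that $\lambda$ is not an eigenvalue at all. In both cases one would like to know how far the spectrum can be from a sequence. The basic instance is $\mu=\delta_1$, that is, problem \eqref{EIG}.

This question goes back to Fu\v c\'\i k, Ne\v cas, Sou\v cek and Sou\v cek \cite{FNSS}, who proved countability of critical values under strong regularity assumptions. Binding and Rynne \cite{BR} found eigenvalues outside the minimax sequence for periodic and Neumann problems with weights or potentials. Brasco and Franzina \cite{BF} found a non-discrete spectrum on two disjoint balls when the $L^p$ constraint is replaced by an $L^q$ constraint with $q<p$. For \eqref{EIG} itself, Bobkov \cite{Bob} recently obtained an eigenvalue outside the minimax sequence, on certain rectangles and for $p>2$ close to $2$. He lists both discreteness and countability of the spectrum as unknown.

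We prove that the spectrum need not even be nowhere dense or of measure zero.

\begin{theorem}\label{MAIN}
Let $N\ge3$, $p\in(1,2)$ and $\tau>0$.

Then there exist a bounded connected open set $\Omega\subset\R^N$ and a nonempty open interval
$I\subset\big(\lambda_1(\Omega),(1+\tau)\lambda_1(\Omega)\big)$ such that every $\lambda\in I$ is an eigenvalue of \eqref{EIG}.

Moreover, each $\lambda\in I$ has a continuum of pairwise non-proportional eigenfunctions, and these span a space of infinite dimension.
\end{theorem}

\begin{corollary}\label{HALF}
Let $N\ge3$, $p\in(1,2)$ and $\tau>0$. Then there exists a bounded open set $\Omega\subset\R^N$ such that
\[ \big[(1+\tau)\lambda_1(\Omega),+\infty\big)\subset\spec(\Omega). \]
\end{corollary}

Thus, on general bounded open sets, the spectrum need not have any gap except arbitrarily close to $\lambda_1$. The domain in Theorem \ref{MAIN} has slits and small holes, which accumulate at one point. We do not treat smooth domains, the cases $N=2$ and $p>2$, or nonlocal operators.

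\subsection{An abstract formulation}

Our domain consists of a large part, which fixes the eigenvalue approximately, and of infinitely many small \emph{switches}. Each switch has two stable states, with slightly different energies. The values obtained from all choices of states fill an interval, for the following reason.

We endow $\mathcal S:=\{-,+\}^{\N}$ with the product topology, and consider a continuous function $\Theta:[\lambda_-,\lambda_+]\times\mathcal S\to\R$ such that:
\begin{enumerate}
\item[$(\Theta_1)$] $\Theta(\lambda_-,s)>\lambda_-$ and $\Theta(\lambda_+,s)<\lambda_+$ for all $s\in\mathcal S$;
\item[$(\Theta_2)$] changing one entry of $s$ from $+$ to $-$ strictly decreases $\Theta(\lambda,s)$;
\item[$(\Theta_3)$] there is an even integer $M$ with this property: if $s_n=-$, and $s_j=+$ for all $j$ in a set $A\subset\{n+1,\dots,n+M\}$ with $M/2$ elements, then reversing the entries with index in $\{n\}\cup A$ does not increase $\Theta(\lambda,s)$.
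\end{enumerate}

\begin{theorem}\label{ABS}
There exist a nonempty open interval $I\subset(\lambda_-,\lambda_+)$ and $n_1\in\N$ such that the following holds. For every $\lambda\in I$ and every choice of the entries $s_n$ with $n\ge n_1$ odd, the remaining entries can be chosen so that $\Theta(\lambda,s)=\lambda$.
\end{theorem}

This is a variant of Kakeya's criterion on the subsums of a series \cite{Kak}. The use of infinitely many two-state variables to produce an interval of critical values comes from Kupka's counterexample to Sard's theorem in infinite dimensions \cite{Kup}.

The real task is to build such variables for \eqref{EIG}, and there are two difficulties. First, a switch must be bistable although it is small. We place it along a segment on which the solution vanishes to high order. Since $p<2$, displacing the solution there by a small constant gains more in $\int|u|^p$ than it costs in $\int|\nabla u|^p$. (Nonuniqueness for forced problems with $p<2$ and $0<\lambda<\lambda_1$ was discovered in \cite{FHTT}. Eigenfunctions obtained by reflection of sectors appear in \cite{ADS}.)

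Second, this effect needs an almost exact balance between the positive and negative parts of the solution, whatever the states of the other switches may be. We obtain the balance from a symmetry, by feeding each switch through very small windows.

\medskip

Section \ref{S2} contains the proof of Theorem \ref{ABS}, and Section \ref{S3} some uniform estimates in wedges. A single switch is studied in Section \ref{S4} and is placed inside the domain in Section \ref{S5}. Theorem \ref{MAIN} is proved in Section \ref{S6}, and its consequences are derived in Section \ref{S7}.

\section{Proof of Theorem \ref{ABS}}\label{S2}

By $(\Theta_2)$ and continuity, $\Theta(\lambda,\cdot)$ is nondecreasing for the coordinatewise order, and $\Theta(\lambda,s^-)<\Theta(\lambda,s^+)$ for the constant sequences $s^\pm$. By $(\Theta_1)$, the average of these two values equals $\lambda$ at some $\lambda=\lambda_0\in(\lambda_-,\lambda_+)$. Uniform continuity gives an open interval $I\ni\lambda_0$ and an index $n_1$ such that, for $\lambda\in I$,
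\[ \Theta(\lambda,s)<\lambda\ \text{ if $s_n=-$ for all $n<n_1$},\qquad \Theta(\lambda,s)>\lambda\ \text{ if $s_n=+$ for all $n<n_1$}.\]

Fix $\lambda\in I$ and the prescribed entries, and call the other entries free. For a finite word $w$ in the letters $\pm$, let $\Theta^\pm(w)$ be the value of $\Theta(\lambda,\cdot)$ when the first free entries are given by $w$ and all later free entries equal $\pm$. For the empty word we have $\lambda\in[\Theta^-(w),\Theta^+(w)]$.

Among any $M$ consecutive indices, at least $M/2$ are free. Hence $(\Theta_3)$ and monotonicity give $\Theta^-(w+)\le\Theta^+(w-)$. It follows that
\[ [\Theta^-(w),\Theta^+(w)]\subset[\Theta^-(w-),\Theta^+(w-)]\cup[\Theta^-(w+),\Theta^+(w+)].\]
We can therefore extend $w$ indefinitely, keeping $\lambda\in[\Theta^-(w),\Theta^+(w)]$. By continuity, the resulting sequence satisfies $\Theta(\lambda,s)=\lambda$. \qed

\section{Uniform estimates near the edge of a wedge}\label{S3}

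From now on $N\ge3$ and $p\in(1,2)$. A constant is \emph{universal} if it depends only on $N$ and $p$. The letters $c,C,\alpha,\vartheta$ and the symbol $\asymp$ refer to positive universal constants, and subscripts indicate further dependence.

For $a,t\ge0$, and for vectors or scalars $\xi,\zeta$, we set
\[ \Phi(a,t):=(a+t)^{p-2}t^2,\qquad D(\xi,\zeta):=|\xi+\zeta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot\zeta .\]
The function $D(\xi,\cdot)$ is convex and
$D(\xi,\zeta)\asymp\Phi(|\xi|,|\zeta|)\asymp\min\{|\zeta|^p,|\xi|^{p-2}|\zeta|^2\}$.
For $s\in[0,1]$ and $\kappa>0$ we have $\Phi(a,st)\le s^p\Phi(a,t)$ and the elementary inequalities
\begin{gather}
t^p\le C\big(\Phi(a,t)+a^p\big),\qquad
\int t^p\le C\int\Phi(a,t)+C\Big(\int\Phi(a,t)\Big)^{\frac p2}\Big(\int a^p\Big)^{1-\frac p2},\label{E1}\\
D(\xi,s\zeta+\zeta')\le(1+\kappa)D(\xi,\zeta)+C_\kappa\Phi(|\xi|,|\zeta'|),\label{E2}\\
|D(\xi,\zeta)-D(\xi',\zeta)|\le C|\xi-\xi'|^{p-1}|\zeta|.\label{E3}
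\end{gather}
In the integral inequality, $a$ and $t$ are nonnegative functions.

We write $x=(y,z)\in\R^2\times\R^{N-2}$ and use polar coordinates $(r,\theta)$ for $y$. For an integer $k\ge2$, let $W:=\{0<\theta<\pi/k\}$, and let $e$ be the unit vector with $\theta=\pi/(2k)$ and $z=0$. There is a function $H=r^\gamma h(\theta)$ which is $p$-harmonic in $W$ and satisfies
\[ H\asymp r^{\gamma-1}\operatorname{dist}(x,\partial W),\qquad|\nabla H|\asymp r^{\gamma-1},\]
with constants depending on $k$ and $p$, and $\gamma\to+\infty$ as $k\to+\infty$. See \cite{Aro} and \cite[Sections 1 and 3]{LS}. We fix $k$, in terms of $p$, so that
\begin{equation}\label{GAMMA} (\gamma-1)(2-p)>2 .\end{equation}

For solutions of $|\Delta_pv|\le2|v|^{p-1}$ we use the Harnack inequality, the Hopf barrier and the local maximum principle \cite{Tru,MZ}, as well as the interior and boundary $C^{1,\alpha}$ estimates \cite{Tol,Lie}. We also use the following standard facts, in balls of universally bounded radius.
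\begin{enumerate}
\item[(a)] A solution vanishing on a hyperplane, or on $\partial W$, extends to a solution by odd reflection.
\item[(b)] (Interpolation.) A function which is bounded in $C^{1,\alpha}$ and is $O(\eta)$ in $L^\infty$ is $O(\eta^\vartheta)$ in $C^{1,\alpha/2}$.
\item[(c)] (Boundary decay.) Let $v\ge0$ satisfy $-\Delta_pv\le2v^{p-1}$ in $B_R$ and vanish on the part outside $B_w$ of a hyperplane through the center. Then $\sup_{B_\varrho}v\le C(\varrho/R)^\vartheta\sup_{B_R}v$ for $w\le\varrho\le R$. This applies to the modulus of a solution with zero boundary values, extended by zero.
\item[(d)] (Carleson estimate.) Let $U$ be $W$ or a half-space, and let $B_R$ be centered on $\partial U$. Let $v>0$ be a solution in $U\cap B_R$, with $v\le\eta$ on $\partial U\cap B_R$. Then $\sup_{U\cap B_{R/2}}v\le C(v(x')+\eta)$ for any $x'\in U\cap B_{R/2}$ at distance $\asymp R$ from $\partial U$.
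\end{enumerate}
For (d), Harnack chains bound $v/v(x')$ by a negative power of $\operatorname{dist}(x,\partial U)/R$. This bounds the mean of a small power of $v$, and the local maximum principle applies to $(v-\eta)^+$.

Finally, we need a theorem of Lewis and Nystr\"om \cite[Theorem 2]{LN}. If two positive $p$-harmonic functions in a Lipschitz domain vanish continuously on a boundary ball, then the logarithm of their ratio is H\"older continuous up to the boundary in a smaller concentric ball. The bounds are scale invariant and depend only on $N$, $p$ and the Lipschitz constant.

\begin{lemma}\label{WEDGE}
Let $v>0$ satisfy $|\Delta_pv|\le v^{p-1}$ in $W\cap B_1$, with $v=0$ on $\partial W\cap B_1$ and $v(e/2)=1$. Then $v\asymp H$ and $|\nabla v|\asymp r^{\gamma-1}$ in $W\cap B_c$.
\end{lemma}

\begin{proof}
Let $x_0\in B_{1/4}$ lie on the edge $\{r=0\}$, let $R$ be small, and set $V(x):=v(x_0+Rx)/v(x_0+Re/2)$. Then $|\Delta_pV|\le R^pV^{p-1}$, and $V\le C$ in $W\cap B_2$ by (d).

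Let $V'$ be $p$-harmonic in $W\cap B_1$ with the boundary values of $V$. Testing the two equations with $V-V'$ gives $\int\Phi(|\nabla V|,|\nabla(V-V')|)\le CR^p$. By \eqref{E1}, the Poincar\'e inequality and uniform H\"older continuity, $|V-V'|\le CR^\vartheta$ in $W\cap B_{3/4}$. By \cite{LN}, there is $a\asymp1$ such that $|V'-aH|\le C|x|^\alpha H$ for $|x|\le c$.

We use these two bounds in the ball of radius $R^{\vartheta/(2\gamma)}$ and scale back. We find that, for every small $\varrho$, there is $a(x_0,\varrho)>0$ with
\[ \sup_{W\cap B_\varrho(x_0)}|v-a(x_0,\varrho)H|\le C\varrho^{\vartheta'}a(x_0,\varrho)\,\varrho^\gamma ,\]
where $\vartheta'>0$ is universal. Hence $a(x_0,\varrho/2)=(1+O(\varrho^{\vartheta'}))\,a(x_0,\varrho)$. These errors are summable over dyadic radii, so the Harnack inequality gives $a(x_0,\varrho)\asymp1$.

By (a) and (b), $\nabla v-a(x_0,\varrho)\nabla H=o(\varrho^{\gamma-1})$ in $W\cap B_{\varrho/2}(x_0)$, uniformly as $\varrho\to0$. Given $x$, we take as $x_0$ its projection on the edge and $\varrho=4r$. This gives the gradient estimate. The estimate for $v$ follows by integrating from the nearest point of $\partial W$.
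\end{proof}

We now insert a spherical obstacle with a small opening around the edge. For $t\in(0,1/2)$, let
\[ O:=\{|x|=2,\ r\ge t\}.\]

\begin{lemma}\label{CELL}
Let $v>0$ solve $-\Delta_pv+Qv^{p-1}=0$ in $(W\cap B_{20})\setminus O$, where $Q\in[0,1]$ is constant. Suppose that $v=0$ on $\partial W$ and on $O$, and that $v(10e)=1$. Set $a:=v(e)$.

Then $c_t\le a\le Ct^\vartheta$, and there is $r_t\in(0,t)$ such that, in $W\cap\{r\le r_t\}$,
\begin{align}
&v\asymp aH,\quad|\nabla v|\asymp ar^{\gamma-1}&&\text{if }|z|\le1,\label{V1}\\
&|\nabla v|\asymp r^{\gamma-1}&&\text{if }3\le|z|\le4,\label{V2}\\
&v\asymp_tH,\quad|\nabla v|\asymp_tr^{\gamma-1}&&\text{if }|z|\le8.\label{V3}
\end{align}
\end{lemma}

\begin{proof}
By (d) and the Harnack inequality, $v\le C$ on $\partial B_3$, hence in $B_3$ by the maximum principle. By (c), $v\le Ct^\vartheta$ on $\partial B_2\setminus O$, hence in $B_2$. The other claims follow from Lemma \ref{WEDGE} and Harnack chains. For \eqref{V1} the chains stay well inside $B_2$, and for \eqref{V2} well outside it, so these constants do not depend on $t$.
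\end{proof}

\section{A bistable functional}\label{S4}

Let $\sR$ be the rotation $\theta\mapsto\theta+2\pi/k$ and $\sS$ the reflection $\theta\mapsto-\theta$. Let $Z$ be the union of the closed half-hyperplanes $\{\theta=j\pi/k\}$, $j\in\mathbb Z$. We take small numbers $\eps,\sigma>0$, a number $q\in[0,2\sigma]$, and a function $v$ as in Lemma \ref{CELL} with $Q=\eps q$. We extend $v$ by odd reflection, so that $v\circ\sR=v$ and $v\circ\sS=-v$.

The relevant scales are
\[ r_1:=\eps^{\gamma/2},\qquad r_2:=\eps^{(\gamma-1)/2},\qquad b:=r_1^{\gamma-1}=r_2^\gamma,\qquad\delta:=r_1^2b^p=\eps r_2^2b^p .\]
Given $0<\kappa_1<\kappa_2\le r_t$, we consider the tubes
\[ G:=\{r<r_2,\ |z|<1\},\qquad\cO:=\{r<\kappa_1,\ |z|<5\},\qquad\cT:=\{r<\kappa_2,\ |z|<7\},\]
and we set $G^\pm:=G\cap\{\pm v>0\}$.

Let $\cW$ be the closure in $W^{1,p}(\cT)$ of the smooth $\sR$-invariant functions vanishing near $Z\setminus\cO$. Let $\cW_0$ be the closure of those which also have compact support in $\cT$. For $\varphi\in\cW$, we denote by $m(\varphi)$ its mean over $G$, and we define $F:=\cC+\cP-\cG$, where
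\[ \cC(\varphi):=\int_\cT D(\nabla v,\nabla\varphi),\qquad \cP(\varphi):=\eps q\int_\cT D(v,\varphi),\qquad\cG(\varphi):=(1+\sigma)\eps\int_{G^-}|v+\varphi|^p .\]
We also set $f_\pm:=\inf\{F(\varphi):\varphi\in\cW_0,\ \pm m(\varphi)\ge0\}$.

\begin{proposition}\label{SWITCH}
There are universal positive constants $t,\kappa_1,\kappa_2,c_0,c_1,C_1$, and a universal Lipschitz function $\chi=\chi(r,|z|)$ with compact support in $\cT$ and equal to $1$ on $\cO$, such that the following holds whenever $\sigma$ and $\eps$ are below universal thresholds.
\begin{enumerate}
\item[(i)] $F(\varphi)\ge\frac12\cC(\varphi)-C_1\delta$ for all $\varphi\in\cW$.
\item[(ii)] If $\varphi\in\cW$ and $F(\varphi)\le-c_0\delta$, then $|m(\varphi)|\ge c_1b$.
\item[(iii)] $f_+\le-4c_0\delta$ and $4c_1\delta\le f_+-f_-\le C_1\delta$.
\item[(iv)] If $\varphi\in\cW$ and $F(\varphi)\le0$, then $F(\chi\varphi)\le F(\varphi)+c_1\delta$.
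\end{enumerate}
\end{proposition}

\begin{proof}
Here $o(1)$ refers to $\eps\to0$, with the other constants fixed. We write $\cC=\cC(\varphi)$ and $m=m(\varphi)$.

\emph{Step 1: Poincar\'e inequalities.} Let $L\ge1$, and let $\bar\varphi(z)$ be the mean of $\varphi(\cdot,z)$ over the disc $\{r<Lr_1\}$. Since $p<2$, the Sobolev--Poincar\'e inequality in the disc $\{r<r_2\}$ gives
\[ \eps\int_G|\varphi-\bar\varphi|^p\le C\eps r_2^2\,r_1^{p-2}\int_G|\nabla\varphi|^p=Cr_1^p\int_G|\nabla\varphi|^p .\]
By \eqref{V1}, $\int_G|\nabla v|^p\le Cb^p=C\delta r_1^{-2}$. Hence \eqref{E1} yields
\begin{equation}\label{P0}
\eps\int_G|\varphi-\bar\varphi|^p\le Cr_1^p\,\cC+Cr_1^{2p-2}\,\cC^{p/2}\delta^{1-p/2}=o(1)(\cC+\delta).
\end{equation}

On $\{r<Lr_1,\ |z|<1\}$ we have $|\nabla v|\le CaL^{\gamma-1}b$. Thus, by Jensen's inequality and \eqref{E1},
\[ r_1^2\int_{|z|<1}|\nabla\bar\varphi|^p\,dz\le CL^{-2}\int_{\{r<Lr_1,\,|z|<1\}}|\nabla\varphi|^p\le CL^{-2}\cC+C(aL^{\gamma-1})^p\delta .\]
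The Poincar\'e inequality in $z$ and \eqref{P0} now give
\begin{equation}\label{P1}
\eps\int_G|\varphi-m|^p\le\nu\,(\cC+\delta),\qquad\nu:=CL^{-2}+C(aL^{\gamma-1})^p+o(1).
\end{equation}
Since $a\le Ct^\vartheta$, we can make $\nu$ as small as we wish by taking $L$ large and then $t$ small.

We repeat this argument on $\{|z|<6\}$, using \eqref{V3}. For $5<|z|<6$ the function $\varphi(\cdot,z)$ vanishes on $Z$, so $|\bar\varphi|^p$ is bounded by $C$ times the mean of $|\nabla\varphi|^p$ over the disc. We obtain
\begin{equation}\label{P2}
\eps\int_G|\varphi|^p\le\big(CL^{-2}+o(1)\big)\,\cC+C_{t,L}\,\delta .
\end{equation}
As $|v|\le Cab$ on $G$ and $\cP\ge0$, this proves (i), provided that $L$ is large.

\emph{Step 2: a test function.} Let $\beta\in(0,1)$ and $\varphi:=\pm\beta b\,\psi_1(r)\psi_2(z)$. Here $\psi_1$ is a cut-off supported in $\{r<\kappa_1\}$ and equal to $1$ for $r\le\kappa_1/2$, while $\psi_2=1$ for $|z|\le3$ and $\psi_2=0$ for $|z|\ge4$. By \eqref{V2}, \eqref{V3} and \eqref{GAMMA},
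\[ \cC(\varphi)\le C\int_0^1\min\big\{(\beta b)^p,(\beta b)^2r^{(\gamma-1)(p-2)}\big\}\,r\,dr+C_{t,\kappa_1}b^2\le C\beta^{p+\frac2{\gamma-1}}\delta+o(\delta).\]
Since $h^{p-2}$ is integrable in $\theta$, we find in the same way that
\[ \cP(\varphi)\le C_t\,\sigma\eps\int_0^1\min\big\{b^p,b^2r^{\gamma(p-2)}\big\}\,r\,dr\le C_t\,\sigma\delta .\]
If $t$ is so small that $|v|\le\beta b/2$ on $G$, then $\cG(\varphi)\ge c\beta^p\delta$. We fix $\beta$ small. We conclude that $f_\pm\le-4c_0\delta$, with $c_0>0$ independent of $L$ and $t$, provided that $t$, then $\sigma$, then $\eps$ are small.

\emph{Step 3: functions of low energy are nearly constant on $G$.} Suppose that $F(\varphi)\le-c_0\delta$. By \eqref{P1},
\[ \cC+c_0\delta\le\cG(\varphi)\le Cr_1^2|m|^p+C\nu(\cC+\delta)+Ca^p\delta .\]
If $\nu$ and $a$ are small, then $\cC+\delta\le Cr_1^2|m|^p$. Together with \eqref{P0} and \eqref{P1}, this gives
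\begin{equation}\label{RIGID}
|m|\ge cb,\qquad\int_{|z|<1}|\bar\varphi-m|^p\,dz\le C\nu|m|^p,
\end{equation}
with constants independent of $L$ and $t$. In particular, (ii) holds.

\emph{Step 4: the two states have different energies.} Suppose in addition that $m>0$, and set $\varphi^*:=-\varphi\circ\sS$. This map preserves $\cW_0$, $\cC$ and $\cP$, and reverses the sign of $m$. By (i) and \eqref{P2}, both $\cC$ and $\eps\int_G|\varphi|^p$ are $O(\delta)$. Hence \eqref{P0} gives
\begin{align*}
\frac{F(\varphi)-F(\varphi^*)}{1+\sigma}&=\eps\int_{G^+}|v+\varphi|^p-\eps\int_{G^-}|v+\varphi|^p\\
&=\eps\int_{G^+}\big(|\bar\varphi+v|^p-|\bar\varphi-v|^p\big)+o(\delta).
\end{align*}
Where $\bar\varphi\ge m/2$, the last integrand is at least $cvm^{p-1}$, because $0<v\le Cab\le m/2$. Elsewhere it is at least
\[ -Cv|\bar\varphi|^{p-1}\ge-Cv\,|\bar\varphi-m|^p/m .\]
By \eqref{RIGID}, the set $\{\bar\varphi<m/2\}\cap\{|z|<1\}$ has measure at most $C\nu$. By \eqref{V1}, the integral of $v$ over each slice $\{z=\text{const}\}$ of $G^+$ is $\asymp abr_2^2$. Therefore, if $\nu$ is small,
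\[ F(\varphi)-F(\varphi^*)\ge(c-C\nu)\,\eps\,abr_2^2\,m^{p-1}-o(\delta)\ge c\,a\,\delta .\]
We now fix $L$ and $t$. Since $a\ge c_t$, we obtain $f_+-f_-\ge4c_1\delta$, after decreasing $c_1$. The upper bound in (iii) follows from (i). Notice that $c_1$ and $C_1$ do not depend on $\kappa_1$ and $\kappa_2$.

\emph{Step 5: the cut-off.} Given $\kappa'>0$, we take $\kappa_2$ small and then $\kappa_1/\kappa_2$ small. Using a logarithmic cut-off in $r$, we find $\chi$ as in the statement, with $0\le\chi\le1$ and $|\nabla\chi|\le\kappa'/r$.

Almost every circle $\{r,z=\text{const}\}$ on which $\nabla\chi\neq0$ lies outside $\cO$, so $\varphi$ vanishes at some of its points. On such a circle, \eqref{V3} and Jensen's inequality give
\[ \int\Phi(|\nabla v|,|\varphi\nabla\chi|)\,d\theta\le C(\kappa')^p\int\Phi(|\nabla v|,|\nabla\varphi|)\,d\theta .\]
By \eqref{E2}, $\cC(\chi\varphi)\le\big(1+\kappa+C_\kappa(\kappa')^p\big)\cC$. Also, $\cP(\chi\varphi)\le\cP(\varphi)$ and $\cG(\chi\varphi)=\cG(\varphi)$. If $F(\varphi)\le0$, then $\cC\le2C_1\delta$ by (i). So (iv) follows by taking $\kappa$, and then $\kappa'$, small.
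\end{proof}

\section{Functional setting towards the proof of Theorem \ref{MAIN}}\label{S5}

Let $\sZ$ be the reflection $z_1\mapsto-z_1$ and let $\iota:=\sS\sZ$. The group $\fG$ generated by $\sR$ and $\iota$ has order $2k$, and $W$ is a fundamental domain for it. We write $\fG A$ for the union of the images of a set $A$. A function $u$ is called \emph{symmetric} if
\[ u\circ\sR=u\qquad\text{and}\qquad u\circ\iota=-u .\]

The large part of the domain will be $\fG P$, where
\[ P:=\Big\{\frac\pi{3k}<\theta<\frac{2\pi}{3k},\ |z|<x\cdot e,\ |x|<R_*\Big\}\]
and $R_*$ is chosen so that $\lambda_1(P)=1$. Let $\Gamma$ be the flat face of $P$ contained in $\{\theta=\pi/(3k)\}$. Let $d$ be the signed distance from the hyperplane of $\Gamma$, positive in $P$.

We fix $\sigma$ as in Proposition \ref{SWITCH}, with $(1+\sigma)/(1-\sigma)\le1+\tau$. We let $\lambda\in[1-\sigma,1+\sigma]$ and $q:=1+\sigma-\lambda$. For $n\ge1$ we set
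\[ R_n:=2^{-n/M}R_0,\qquad\ell_n:=\frac{R_n-R_{n+1}}{50},\qquad\eta_n:=R_n^{B_0},\qquad h_n:=R_n^{B_1},\qquad w_n:=R_n^{B_2}.\]
The parameters are chosen in this order: first the universal exponents $1\ll B_0\ll B_1\ll B_2$, then a large even integer $M$, and finally a small $R_0$. It is essential that universal constants do not depend on $M$. From now on, $o(1)$ refers to $R_0\to0$, uniformly in $n$ and $\lambda$.

On the sphere $\{|x|=(R_n+R_{n+1})/2\}$, let $o_n$ be the point of the positive $z_1$-axis, and let $x_n$ be the point of $\Gamma$ with $z=0$. We use Section \ref{S4} with $\eps=\eps_n:=\ell_n^p$, and denote the corresponding $b$ and $\delta$ by $b_n$ and $\delta_n$. The images of $O,\cO,\cT,G,G^-$ under $x\mapsto o_n+\ell_nx$ carry the subscript $n$, and $m_n(u)$ is the mean of $u$ over $G_n$.

We define a \emph{room} $S_n$, a \emph{window} $\omega_n$, and a half-ball $Y_n$ with curved boundary $\Sigma_n$:
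\begin{gather*}
S_n:=\big(W\cap\{R_{n+1}<|x|<R_n\}\big)\setminus\big(\overline P\cup O_n\cup\sZ O_n\big),\\
\omega_n:=\Gamma\cap B_{w_n}(x_n),\qquad Y_n:=P\cap B_{h_n}(x_n),\qquad\Sigma_n:=P\cap\partial B_{h_n}(x_n).
\end{gather*}
The set $\widetilde S_n:=S_n\cup\omega_n\cup Y_n$ is open, connected and $\sZ$-invariant. We join its $2k$ copies along two short portions of the edge, by setting
\[ \cD_n:=\fG\widetilde S_n\cup\cO_n\cup\iota\cO_n .\]

A function $g$ on $\partial B_{h_n}(x_n)$ is an \emph{admissible datum} if it is odd with respect to the hyperplane of $\Gamma$ and
\[ \big\|h_n^{-1}(g-d)(x_n+h_n\,\cdot)\big\|_{C^{1,\alpha/2}(\partial B_1)}\le\eta_n .\]
These data form a compact set in $C^1$, and they satisfy $|g-d|\le C\eta_nd$ on $\Sigma_n$. Let $X_g$ be the class of symmetric functions in $W^{1,p}(\cD_n)$ that equal $g$ on $\Sigma_n$ and vanish on $\partial\cD_n\setminus\fG\overline{\Sigma_n}$, in the sense of $W^{1,p}_0$.

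We first work with a potential, which will later be replaced by holes. Let
$E_n:=\fG S_n\setminus\overline{G_n^-\cup\iota G_n^-}$ and
\begin{align*}
\cJ(u)&:=\int_{\cD_n}\big(|\nabla u|^p-\lambda|u|^p\big)+(1+\sigma)\int_{E_n}|u|^p,\\
\cJ^\circ(u)&:=\cJ(u)+(1+\sigma)\int_{G_n^-\cup\iota G_n^-}|u|^p .
\end{align*}
Both functionals are coercive, since $\cD_n\subset B_{R_0}$. In $\cJ^\circ$, the coefficient of $|u|^p$ is $q\ge0$ in the rooms and $-\lambda$ in the half-balls.

Let $U_g$ minimize the part of $\cJ^\circ$ over $\widetilde S_n$, with boundary values $g$ on $\Sigma_n$ and zero elsewhere. It is positive by the Harnack inequality. It is unique, since the functional is strictly convex in $u^p$ along non-proportional positive functions \cite{DS}. Taking the maximum and the minimum of two minimizers shows that $U_g$ is monotone in $g$. Hence $U_n:=U_d$ is $\sZ$-invariant and
\begin{equation}\label{BAL}
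|U_g-U_n|\le C\eta_nU_n\quad\text{in }\widetilde S_n .
\end{equation}
We set
\[ A_n:=U_n(o_n+10\ell_ne),\qquad\Delta_n:=2\ell_n^{N-p}A_n^p\delta_n .\]
By uniqueness, these positive numbers depend continuously on $\lambda$.

\begin{lemma}\label{HARDY}
If $\varphi\in W^{1,p}(Y_n)$ vanishes on $\Sigma_n$, then
$\int_{Y_n}D(U_g,\varphi)\le Ch_n^p\int_{Y_n}D(\nabla U_g,\nabla\varphi)$.
\end{lemma}

\begin{proof}
We have $-\Delta_pU_g\le2(\sup U_g)^{p-1}\mathbf 1_{Y_n}$. Comparison with a radial function gives $\sup U_g\le2h_n+Ch_n^{p/(p-1)}\sup U_g$, so that
\begin{equation}\label{SUPU} U_g\le3h_n .\end{equation}
In $Y_n$ the function $U_g$ is $p$-superharmonic, hence $U_g\ge d/2$. Moreover, $|\nabla U_g|\le Ch_n/d$ in $Y_n$. This follows from the interior estimates away from $\Sigma_n$, and from (a) and the boundary estimates near $\Sigma_n$.

After scaling, it is enough to show that
\[ \int_0^l\Phi(s,|\varphi|)\,ds\le CK,\qquad K:=\int_0^l\Phi(1/s,|\varphi'|)\,ds,\]
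on each segment normal to $\Gamma$, where $l\le1$ and $\varphi(l)=0$. Let $S:=\int_0^l|\varphi'|$. We split this integral according to whether $|\varphi'|\ge1/s$ or not, and use H\"older's inequality and $\int_0^1s^{p-2}\,ds<+\infty$. This gives $S\le C(K^{1/p}+K^{1/2})$, hence $\Phi(1,S)\le CK$. Since $\Phi(s,|\varphi|)\le s^{p-2}\Phi(1,S)$, the claim follows.
\end{proof}

\begin{lemma}\label{DOUBLE}
For $1\le j\le M$ we have $\Delta_{n+j}\ge c\,\Delta_n$.
\end{lemma}

\begin{proof}
Let $\varrho:=R_n/R_{n+j}\in[1,2]$. The ratios $\ell_{n+j}/\ell_n$ and $\delta_{n+j}/\delta_n$ are universal powers of $\varrho$, so we only need $A_{n+j}\ge cA_n$. Let $\Sigma':=\partial B_{2w_n}(x_n)\cap\{d<0\}$.

Let $S:=\sup_{\omega_n}U_n$. The maximum principle gives $U_n\le S$ in $S_n$. By \eqref{SUPU}, the function $2(d-d^2)+S$ is an upper barrier for $U_n$ in $Y_n$. Therefore $U_n\le S+2Kw_n$ in $B_{Kw_n}(x_n)$. If $K$ is a large universal constant, (c) gives $S\le\frac12(S+2Kw_n)$. Thus $S\le Cw_n$, and the boundary gradient estimate gives $U_n\le C|d|$ on $\Sigma'$.

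The function $\widetilde U(x):=\varrho\,U_{n+j}(x/\varrho)$ is defined in the same room $S_n$. Its window has center $x_n$ and radius $\varrho^{1-B_2}w_n\asymp w_n$, and $\widetilde U\ge d$ in its half-ball. A Harnack chain through the window and the Hopf barrier give $\widetilde U\ge c|d|$ on $\Sigma'$.

In $S_n$ we have $-\Delta_p\widetilde U+q\widetilde U^{p-1}\ge0$, because $q\ge0$ and $\varrho\ge1$. The comparison principle yields $\widetilde U\ge cU_n$ in $S_n\setminus B_{2w_n}(x_n)$, and the claim follows.
\end{proof}

We denote by $\cE^+$, $\cE^-$ and $\cE^0$ the infima of $\cJ$ over $X_g$ under the constraints $m_n\ge0$, $m_n\le0$ and $m_n=0$, respectively.

\begin{proposition}\label{ROOM}
For every $\lambda$ and every admissible $g$,
\[ \cE^0\ge\cE^++c_0\Delta_n\qquad\text{and}\qquad2c_1\Delta_n\le\cE^+-\cE^-\le2C_1\Delta_n .\]
\end{proposition}

\begin{proof}
Let $u_0\in X_g$ be the symmetric extension of $U_g$. We write $u\in X_g$ as $u=u_0+\varphi$. On $\cT_n$ we pass to the variables of Section \ref{S4} and divide all functions by $A_n$. Then $U_n$ becomes a function $v$ as in Lemma \ref{CELL}, and $\varphi\in\cW$.

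On each sector, $u_0$ is a signed copy of $U_g$ or of $U_g\circ\sZ$. By \eqref{BAL}, (a) and (b), applied sector by sector,
\begin{equation}\label{CLOSE}
|u_0-v|+|\nabla u_0-\nabla v|\le C\eta_n^\vartheta\quad\text{a.e. in }\cT .
\end{equation}
We fix $B_0$ so large that $\eta_n^{\vartheta(p-1)}=o(\delta_n)$. This choice is independent of $M$. Since $v$ has zero mean over $G$, we have $m(u)=m(\varphi)+o(b_n)$.

Define $\mathcal N(\varphi)$ by $\cJ(u)=\cJ^\circ(u_0)+2\ell_n^{N-p}A_n^p\,\mathcal N(\varphi)$. We claim that
\begin{equation}\label{EXP}
\mathcal N(\varphi)\ge F(\varphi)-o(1)\big(\delta_n+\cC(\varphi)\big),
\end{equation}
and that $|\mathcal N(\varphi)-F(\varphi)|\le o(1)(\delta_n+\cC(\varphi))$ if $\varphi$ is supported in $\cT_n\cup\iota\cT_n$.

Indeed, $\cJ^\circ(u)-\cJ^\circ(u_0)$ is the sum of the linear term $d\cJ^\circ(u_0)\varphi$ and of the integrals of the remainders $D$. Outside $\cT_n\cup\iota\cT_n$ these remainders give a nonnegative contribution, by $q\ge0$ and Lemma \ref{HARDY}. The two tubes give equal contributions, by symmetry.

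Since $u_0$ is a solution in each sector, the linear term equals $2\,d\cJ^\circ(u_0)(\chi\varphi)$. It would vanish if $u_0$ were replaced by $v$, which is a solution in the whole of $\cT$. By \eqref{CLOSE} and \eqref{E3}, replacing $u_0$ by $v$ in the linear term, in the remainders over $\cT$ and in the integral over $G^-$ causes an error of at most
\[ C\eta_n^{\vartheta(p-1)}\big(1+\|\varphi\|_{W^{1,p}(\cT)}^p\big)\le o(\delta_n)\big(1+\cC(\varphi)\big).\]
Here we used \eqref{E1} and the Poincar\'e inequality. This proves the claim.

We now apply Proposition \ref{SWITCH}. Let $\widehat\cE^{\,\pm}$ and $\widehat\cE^{\,0}$ be the infima of $\mathcal N$ under the three constraints. Almost minimizers for $f_\pm$ satisfy $\cC\le C\delta_n$ and $\pm m\ge c_1b_n$. Their symmetric extensions are thus admissible, and $\widehat\cE^{\,\pm}\le f_\pm+o(\delta_n)$.

Conversely, suppose that $\mathcal N(\varphi)\le-2c_0\delta_n$. By \eqref{EXP} and (i), $F(\varphi)\le\mathcal N(\varphi)+o(\delta_n)$. By (ii), $m(u)$ is nonzero and has the sign of $m(\varphi)=m(\chi\varphi)$. Hence $\widehat\cE^{\,0}\ge-2c_0\delta_n$. By (iv), we also get $\widehat\cE^{\,\pm}\ge f_\pm-c_1\delta_n-o(\delta_n)$. The conclusion now follows from (iii).
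\end{proof}

To remove the potential, we use the ``strange term'' of Cioranescu and Murat \cite{CM}, in its version for $1<p<N$ \cite{AB}. Let $E$ be a bounded open set with negligible boundary, and let $V>0$ be a constant. In each cube of the lattice $i^{-1}\mathbb Z^N$ whose closure lies in $E$, place a concentric closed ball of radius $c(N,p,V)\,i^{-N/(N-p)}$. Call $K^i$ the union of these balls. For the right constant $c(N,p,V)$, the following holds as $i\to+\infty$.
\begin{itemize}
\item If $u_i\rightharpoonup u$ in $W^{1,p}(E)$ and $u_i=0$ on $K^i$, then
\[ \liminf\int_E|\nabla u_i|^p\ge\int_E\big(|\nabla u|^p+V|u|^p\big).\]
\item There are Lipschitz functions $0\le\zeta_i\le1$, equal to $0$ on $K^i$ and to $1$ outside $E$, which tend to $1$ in measure and satisfy
$\int_E|\nabla(\zeta_iu)|^p\to\int_E(|\nabla u|^p+V|u|^p)$ for every Lipschitz $u$.
\end{itemize}
The functions $\zeta_i$ are the truncated capacitary profiles of the balls.

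\begin{proposition}\label{HOLES}
There is a $\fG$-invariant finite union $K_n\subset E_n$ of disjoint closed balls with the following property. Let $\cE_n^\pm(g,\lambda)$ and $\cE_n^0(g,\lambda)$ be the minima of $\int_{\cD_n}(|\nabla u|^p-\lambda|u|^p)$ among the functions $u\in X_g$ that vanish on $K_n$, under the three constraints above. Then, for every $\lambda$ and every admissible $g$,
\begin{equation}\label{GAP}
\cE_n^0>\cE_n^+\qquad\text{and}\qquad c_1\Delta_n\le\cE_n^+-\cE_n^-\le3C_1\Delta_n .
\end{equation}
\end{proposition}

\begin{proof}
We perforate $E_n\cap W$ as above, with $V=1+\sigma$, and transport the balls by $\fG$. Suppose that, for infinitely many $i$, \eqref{GAP} fails for some $(g_i,\lambda^i)$. Along a subsequence, $\lambda^i\to\lambda$ and $g_i\to g$ in $C^1$, with $g$ admissible.

The functionals are uniformly coercive and the constraints are weakly closed. So the lower limits of the three minima are at least $\cE^+$, $\cE^-$ and $\cE^0$, respectively.

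By Proposition \ref{ROOM}, the values $\cE^\pm$ are approached by Lipschitz functions of $X_g$ with $\pm m_n>0$. We multiply such a function by the $\fG$-invariant extension of $\zeta_i$, and correct its boundary values near $\fG\Sigma_n$ by a term that tends to zero in $W^{1,p}$. The constraint still holds for large $i$. Hence the first two minima converge to $\cE^+$ and $\cE^-$. This contradicts Proposition \ref{ROOM} and the continuity of $\Delta_n$.
\end{proof}

\section{Proof of Theorem \ref{MAIN}}\label{S6}

We define
\[ \Omega:=\fG P\cup\bigcup_{n\ge1}\big(\cD_n\setminus K_n\big),\qquad P^\circ:=P\setminus\bigcup_{n\ge1}\overline{Y_n}.\]
The set $\Omega$ is open, bounded, connected and $\fG$-invariant. For $s\in\mathcal S$, we let
\[ \Theta(\lambda,s):=\inf\frac1{2k}\left(\int_\Omega|\nabla u|^p-\lambda\int_{\Omega\setminus\fG P^\circ}|u|^p\right).\]
The infimum is taken over the symmetric functions $u\in W^{1,p}_0(\Omega)$ such that
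\[ \int_{P^\circ}(u^+)^p=1\qquad\text{and}\qquad s_n\,m_n(u)\ge0\ \text{ for all }n .\]

\begin{lemma}\label{BASIC}
The infimum is attained, and the function $\Theta$ is continuous. Moreover, $\Theta=1+o(1)$ and $\lambda_1(\Omega)\ge1-o(1)$.
\end{lemma}

\begin{proof}
Since $\Omega\setminus\fG P^\circ\subset B_{R_0}$, the Sobolev inequality bounds the negative term by $CR_0^p\int|\nabla u|^p$. Weak compactness then gives minimizers, as well as the lower semicontinuity of $\Theta$.

For upper semicontinuity, we multiply a minimizer by a radial cut-off which is $0$ in $B_{R_n}$ and $1$ outside $B_{R_n+\ell_n}$. The product satisfies the sign constraints of every sequence that agrees with $s$ before the index $n$. By Hardy's inequality, it converges to the minimizer as $n\to+\infty$.

Let now $\zeta$ be a logarithmic cut-off, equal to $0$ in $B_{R_0}$ and to $1$ outside $B_{\sqrt{R_0}}$. For $u\in W^{1,p}_0(\Omega)$ we have $\zeta u\in W^{1,p}_0(\fG P)$. Hardy's inequality gives
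\[ \|\nabla(\zeta u)\|_p\le(1+o(1))\|\nabla u\|_p,\qquad\|(1-\zeta)u\|_p\le o(1)\|\nabla u\|_p .\]
Hence $\lambda_1(\Omega)\ge1-o(1)$, and so $\Theta\ge1-o(1)$. The symmetric extension of the first eigenfunction of $P$ gives $\Theta\le1+o(1)$.
\end{proof}

A minimizer $u$ satisfies $\|\nabla u\|_p\le C$. In $\Omega\cap W$, away from the tubes $G_n$ and $\iota G_n$, it solves
\begin{equation}\label{EL}
-\Delta_pu=\Theta(\lambda,s)\,(u^+)^{p-1}\mathbf 1_{P^\circ}+\lambda|u|^{p-2}u\,\mathbf 1_{\Omega\setminus P^\circ}.
\end{equation}
The next lemma shows that every room receives an admissible datum, whatever the sequence $s$ is.

\begin{lemma}\label{DATA}
Let $u$ be a minimizer. For each $n$ there are $a_n>0$ and an admissible datum $g_n$ such that $u=a_ng_n$ on $\Sigma_n$. Moreover, $a_{n+j}\ge c\,a_n$ for $1\le j\le M$, and $u\ge0$ in $P^\circ$.
\end{lemma}

\begin{proof}
We argue by induction on $n$, assuming that $u\ge0$ on $\Sigma_j$ for all $j<n$. Let $J:=\{j:R_j\le8R_n\}$. The local maximum principle and (c) give
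\[ |u|\le C_MR_j^{-N/p}(\varrho/R_j)^\vartheta\quad\text{in }B_\varrho(x_j),\qquad\text{for }w_j\le\varrho\le\ell_j/2 .\]
Thus, if $B_1$ and $B_2$ are large and $R_0$ is small, for all $j\in J$ we have
\[ |u|\le\beta_1:=R_n^{\vartheta B_1/2}\ \text{ on }\overline{Y_j},\qquad|u|\le\beta_2:=R_n^{\vartheta B_2/2}\ \text{ on }\omega_j .\]

By \eqref{EL}, $u$ is $p$-superharmonic in $P^\circ$. Its boundary values there are at least $-\beta_1$, since every $j\notin J$ is smaller than $n$. Hence $\tilde u:=u+2\beta_1$ satisfies $\tilde u\ge|u|$ and $|\Delta_p\tilde u|\le2\tilde u^{p-1}$ in $P\setminus\bigcup_{j\notin J}\overline{Y_j}$.

The normalization and the Sobolev inequality imply that $u\ge c$ at some point of a universal compact subset of $P$. A Harnack chain along the ray through $e$ then gives $\tilde u(R_ne)\ge cR_n^{B}$, for a universal $B$. If $B_1$ is large, $\beta_1$ is negligible compared with this quantity. Therefore
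\[ \mu_n:=u(R_ne)\ge cR_n^{B},\qquad\beta_1=o(\mu_n),\]
and the Harnack inequality gives $u(R_{n+j}e)\asymp\mu_n$ for $j\le M$.

Consider the half-ball $Y:=P\cap B_{c'R_n}(x_n)$, with $c'$ small and universal. By (d) and the Hopf barrier,
\begin{equation}\label{TWO}
c\,\mu_n\,d/R_n\le\tilde u\le C\mu_n\quad\text{in }Y .
\end{equation}
Let $u'$ solve $\Delta_pu'=\Delta_pu$ in $Y$, with boundary values $\operatorname{sign}(u)(|u|-\beta_2)^+$. Then $|u-u'|\le\beta_2$ by comparison, and $u'$ vanishes on the whole flat part of $\partial Y$. The boundary $C^{1,\alpha}$ estimate gives a number $a_n$ such that
\begin{equation}\label{LIN}
|u-a_nd|\le\beta_2+C\mu_n\big(|x-x_n|/R_n\big)^{1+\alpha}\quad\text{in }Y .
\end{equation}
We compare \eqref{TWO} and \eqref{LIN} at a point of the normal to $\Gamma$ through $x_n$, at a distance which is a small universal multiple of $R_n$. This gives $a_n\asymp\mu_n/R_n$.

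If $B_2$ is large in terms of $B_1$, it follows from \eqref{LIN} that
\[ \Big|\frac u{a_n}-d\Big|\le C\,h_n\,R_n^{\alpha(B_1-1)}\quad\text{in }P\cap\{h_n/2<|x-x_n|<2h_n\}.\]
The function $u$ vanishes on the flat boundary of this half-annulus. If $B_1$ is large in terms of $B_0$, then (a) and (b) show that $g_n:=u/a_n$, extended oddly, is admissible. In particular $u>0$ on $\Sigma_n$, and the induction is complete.

The bound $a_{n+j}\ge c\,a_n$ follows from $a_n\asymp\mu_n/R_n$ and $\mu_{n+j}\asymp\mu_n$. Finally, $u\ge0$ in $P^\circ$ by the minimum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $u$ be a minimizer for $\Theta(\lambda,s)$. The sets $\cD_n$ are pairwise disjoint and do not meet $\fG P^\circ$. So we may replace $u$ in $\cD_n$ by any function of $a_nX_{g_n}$ that vanishes on $K_n$, without affecting the normalization or the other constraints. Consequently,
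\[ \int_{\cD_n}\big(|\nabla u|^p-\lambda|u|^p\big)=a_n^p\,\cE_n^{s_n}(g_n,\lambda).\]
Since $\cE_n^0>\cE_n^+>\cE_n^-$ by \eqref{GAP}, no sign constraint is active:
\begin{equation}\label{STRICT}
s_n\,m_n(u)>0\quad\text{for all }n .
\end{equation}

We now check the assumptions of Theorem \ref{ABS}, with $\lambda_\pm=1\pm\sigma$. Continuity and $(\Theta_1)$ follow from Lemma \ref{BASIC}.

Suppose that $s'$ is obtained from $s$ by reversing finitely many entries. In each of the corresponding sets $\cD_n$, we replace $u$ by $a_n$ times a minimizer for the opposite constraint. This gives
\[ 2k\big(\Theta(\lambda,s')-\Theta(\lambda,s)\big)\le\sum_{n:\ s'_n\ne s_n}s_n'\,a_n^p\,\big(\cE_n^+-\cE_n^-\big)(g_n,\lambda).\]
Together with \eqref{GAP}, this proves $(\Theta_2)$. In the situation of $(\Theta_3)$, by \eqref{GAP} and Lemmas \ref{DOUBLE} and \ref{DATA}, the right-hand side is at most
\[ 3C_1a_n^p\Delta_n-c_1\sum_{j\in A}a_j^p\Delta_j\le(3C_1-cM)\,a_n^p\Delta_n .\]
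The constants are universal. We fix $M\ge3C_1/c$ large and even, and then $R_0$ small enough for all the previous arguments and for $\lambda_1(\Omega)\ge1-\sigma$. Thus $(\Theta_3)$ holds.

Let $I$ and $n_1$ be given by Theorem \ref{ABS}. Take $\lambda\in I$, take $s$ with $\Theta(\lambda,s)=\lambda$, and let $u$ be a minimizer. A test function in $C^\infty_c(\Omega)$ meets only finitely many tubes. By \eqref{STRICT}, all small symmetric variations of this kind respect the sign constraints. Since $u\ge0$ in $P^\circ$ and $\Theta(\lambda,s)=\lambda$, we obtain
\[ \int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla\psi=\lambda\int_\Omega|u|^{p-2}u\,\psi\]
for every symmetric $\psi\in C_c^\infty(\Omega)$. As $u$ is symmetric, neither side changes when an arbitrary $\psi$ is replaced by its signed average over $\fG$. Hence $u$ solves \eqref{EIG}.

Thus $I\subset\spec(\Omega)\cap(1-\sigma,1+\sigma)$. Since $I$ is open and $\lambda_1(\Omega)\ge1-\sigma$, we have $I\subset(\lambda_1(\Omega),(1+\tau)\lambda_1(\Omega))$.

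It remains to count the eigenfunctions for a given $\lambda\in I$. By Theorem \ref{ABS} and \eqref{STRICT}, the signs of $m_n(u)$ for odd $n\ge n_1$ can be prescribed arbitrarily. Different prescriptions give distinct eigenfunctions. These are nonnegative and normalized in $P^\circ$, hence pairwise non-proportional. If they spanned a space of finite dimension, some nontrivial finite combination $\sum\xi_nm_n$ over those indices would vanish on it. This is impossible, because we can choose $m_n(u)$ with the sign of $\xi_n$ whenever $\xi_n\neq0$.
\end{proof}

\section{Applications}\label{S7}

\begin{proof}[Proof of Corollary \ref{HALF}]
Let $\Omega_0$ and $I$ be given by Theorem \ref{MAIN}, and take $[\lambda',\lambda'']\subset I$ with $\lambda'<\lambda''$. Set $t_j:=(\lambda'/\lambda'')^{j/p}$ for $j\ge0$. Since $\sum t_j<+\infty$, there are disjoint translates of the sets $t_j\Omega_0$ whose union $\Omega$ is bounded.

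An eigenfunction of one component, extended by zero, is an eigenfunction of $\Omega$. Hence $\spec(\Omega)$ contains all the intervals $t_j^{-p}[\lambda',\lambda'']$, whose union is $[\lambda',+\infty)$. Also, $\lambda_1(\Omega)=\lambda_1(\Omega_0)$ and $\lambda'<(1+\tau)\lambda_1(\Omega_0)$.
\end{proof}

The value $\tau=0$ cannot be reached on any bounded open set. Indeed, the first eigenvalue of each component is isolated \cite{Lin}, and by the Faber--Krahn inequality only finitely many components have an eigenvalue below a given bound.

The phenomenon can be produced by an arbitrarily localized change of any given set.

\begin{corollary}
Let $N\ge3$ and $p\in(1,2)$. Let $\Omega_0\subset\R^N$ be bounded and open, and let $B$ be any ball. Then there is a bounded open set $\Omega$, with $\Omega\setminus\overline B=\Omega_0\setminus\overline B$, whose spectrum contains a half-line.
\end{corollary}

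\begin{proof}
Add to $\Omega_0\setminus\overline B$ a scaled copy of the set in Corollary \ref{HALF}, contained in $B$.
\end{proof}

Finally, we return to the minimax eigenvalues used in existence theories such as \cite{DPSV}.

\begin{corollary}
Let $\Omega$ and $I$ be as in Theorem \ref{MAIN}. The critical values of the Rayleigh quotient on $W^{1,p}_0(\Omega)\setminus\{0\}$ form a set with nonempty interior. All but finitely many points of $I$ are eigenvalues that belong neither to the sequence defined by the genus nor to the one defined by the cohomological index.
\end{corollary}

\begin{proof}
The critical values are exactly the eigenvalues, and both sequences diverge.
\end{proof}

\end{document}
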